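\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Op}{\mathsf{O}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Area}{\operatorname{Area}}

\title[Angle polygons \& the planar TS/ST conjecture]{Angle polygons and the planar topological string/spectral theory conjecture for toric Calabi--Yau threefolds}
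\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We treat the Newton polygon of a mirror curve as a space of angle structures, and we locate the maximisers of its volume functional under Gaussian perturbations.

We then use these maximisers to estimate the spectral determinant of the quantum mirror curve as $\hbar\to\infty$. This proves the planar part of the topological string/spectral theory conjecture for every lattice polygon with an interior lattice point and all positive mass parameters: in the 't~Hooft limit, the logarithm of the determinant is given at leading order by the genus zero prepotential.

Finally, for fixed coefficients, we show that the ground state energy is $\hbar/2\pi^2$ times the maximal hyperbolic volume of an angle structure, up to $O(\log\hbar)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 2003, Aganagic, Dijkgraaf, Klemm, Mari\~no and Vafa proposed to study the topological string on a toric Calabi--Yau threefold by quantising its mirror curve \cite{ADKMV}. The threefold is encoded by a lattice polygon $\Pi$, and the quantum curve is an operator
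$$\Op=\sum_{\nu\in\partial\Pi\cap\Z^2}c_\nu\, e^{\nu_1\mathsf x+\nu_2\mathsf p},\qquad [\mathsf x,\mathsf p]=i\hbar,$$
on $L^2(\R)$. Grassi, Hatsuda and Mari\~no conjectured an exact formula for its spectral determinant in terms of enumerative invariants of the threefold \cite{GHM}. Codesido, Grassi and Mari\~no extended the conjecture to curves of any genus \cite{CGM}. It is now called the \emph{topological string/spectral theory} (TS/ST) conjecture.

The ordinary topological string should appear in the \emph{'t~Hooft limit}, where $\hbar\to\infty$ and the logarithms of the coefficients grow like $\hbar$. The leading term of this limit is called \emph{planar}. Informally, the prediction for it reads as follows.

\begin{conj}[see \cite{GHM,MZ,KMZ,CGM} and Conjecture \ref{conj}]\label{conj:intro}
In the 't~Hooft limit, the logarithm of the spectral determinant grows like $\hbar^2$ times the genus zero prepotential of the mirror curve. The first spectral traces decay exponentially, and their rates are periods of the curve at its maximal conifold point.
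\end{conj}

To our knowledge, all earlier evidence for Conjecture \ref{conj:intro} requires an explicit integral kernel for $\Op^{-1}$. Kashaev and Mari\~no found one for triangles with three monomials, in terms of Faddeev's quantum dilogarithm \cite{KM}. The resulting matrix models were studied in \cite{MZ,CGM}, and local $\mathbb P^1\times\mathbb P^1$ was treated in \cite{KMZ}. Zakany computed the planar limit in the cases where a one-cut matrix model is available \cite{Za}. Doran, Kerr and Sinha Babu proved the predicted dilogarithm identities for conifold periods in two infinite families of triangles \cite{DKS}. For a general polygon no kernel is known. In this paper we prove Conjecture \ref{conj:intro} for all polygons.

Our argument has a feature in common with the proof by Ben Aribi, Gu\'eritaud and Piguet-Nakazawa of the volume conjecture for the Teichm\"uller TQFT \cite{AK} of twist knots \cite{BGP}; see \cite{BW} for its later development. There, a choice of dihedral angles shifts the integrand of a partition function. The best choice is found by maximising a concave volume functional, following Casson and Rivin \cite{FG}. An interior maximiser solves the gluing equations, and this gives sharp estimates on an unbounded contour. We maximise a concave functional separately at each point of the phase plane, which removes the need for a kernel.

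\medskip

The first part of the paper (Section \ref{sec:geom}) is geometric. A Harnack curve $P$ with Newton polygon $\Pi$ defines a concave function $\tau$ on $\Pi$. When $P=1+X+Y$, the polygon is the triangle of dihedral angles of an ideal tetrahedron, and $\pi\tau$ is its hyperbolic volume.

\begin{theorem}[Theorem \ref{thm:geom}]
For $w\in\R^2$, let $M(w)$ be the maximum of $\tau(v)+v\cdot w-\pi|v|^2/2$ over $v\in\Pi$. Then $\Psi(w)=|w|^2/4\pi-M(w)$ is subharmonic. Its Laplacian is $1/\pi$ times the indicator function of the set where the maximiser is a lattice point. Up to measure zero, this set consists of translates of the components of the complement of the amoeba of $P$.
\end{theorem}

Lattice maximisers play the role of flat tetrahedra. They had to be excluded in \cite{BGP}, whereas here they carry the spectrum. The passage from $\tau$ to $\Psi$ is a form of the classical Lewy transform for the Monge--Amp\`ere equation, which was used for dimer models in \cite{ADPZ}.

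\medskip

The second part (Sections \ref{sec:int} and \ref{sec:proof}) is analytic, and contains our main result.

\begin{theorem}[Theorem \ref{thm:main}]
Conjecture \ref{conj:intro} holds for every convex lattice polygon with an interior lattice point, and for all positive mass parameters.
\end{theorem}

To prove it, we write the logarithmic derivatives of the determinant as integrals over the phase plane, and we show that their integrands are governed by $\Psi$. Coherent states were used for these operators by Laptev, Schimmer and Takhtajan, to obtain Weyl laws at fixed $\hbar$ \cite{LST}. Our estimates follow a pattern that is standard for weighted Bergman kernels \cite{Be,AHM}: the maximum principle gives the upper bound, and H\"ormander's theorem gives the lower bound. The new point is that the relevant subharmonic envelope is $\Psi$, so that the mirror curve can be read off from the operator.

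\medskip

In the third part (Section \ref{sec:vol}) the coefficients $c_\nu$ do not depend on $\hbar$, and the result takes the form of a volume conjecture. Let $V_1,\dots,V_m$ be the vertices of $\Pi$ in counterclockwise order, let $e_i=V_i-V_{i-1}$, and let $\Lambda$ be the Lobachevsky function.

\begin{theorem}[Theorem \ref{thm:vol}]
Suppose that $0$ is interior to $\Pi$, and let $e^{E_0}$ be the lowest eigenvalue of $\Op$. As $\hbar\to\infty$,
$$E_0=\frac{\hbar}{2\pi^2}\,\max_\alpha\sum_{i<j}\det(e_i,e_j)\,\Lambda(\alpha_i+\dots+\alpha_{j-1})+O(\log\hbar),$$
where $\alpha$ ranges over the positive angles with $\sum\alpha_i=\pi$ and $\sum\alpha_iV_i=0$.
\end{theorem}

These results concern the leading order only. We do not prove the higher genus corrections, nor the exact formula of \cite{GHM,CGM} at finite $\hbar$.

The paper is organised as follows. Section \ref{sec:prelim} recalls the definitions and the results that we quote. Section \ref{sec:geom} studies the volume functional, and Section \ref{sec:int} gives the integral formula. Section \ref{sec:proof} proves the conjecture, and Section \ref{sec:vol} treats fixed coefficients.

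\section{Preliminaries and notation}\label{sec:prelim}

Throughout, $\Pi\subset\R^2$ is a convex lattice polygon with interior lattice points $\nu^1=0,\nu^2,\dots,\nu^g$, where $g\geqslant1$. We write $L=\Pi\cap\Z^2$ and $L_\partial=\partial\Pi\cap\Z^2$, and we set
$$k=\hbar/2\pi.$$

\subsection{Quantum mirror curves}

On $L^2(\R)$, let $\mathsf x$ be multiplication by the variable and let $\mathsf p=-i\hbar\,d/dx$. For $v\in\R^2$, let $\T_v=\exp(v_1\mathsf x+v_2\mathsf p)$ and $q_v(\psi)=\|\T_{v/2}\psi\|^2\in[0,\infty]$.

Take coefficients $c_\nu\geqslant0$ for $\nu\in L_\partial$, positive at the vertices. The \emph{quantum mirror curve} $\Op$ is the self-adjoint operator of the closed form
$$Q_\partial=\sum_{\nu\in L_\partial}c_\nu q_\nu .$$
Let $\mathcal D$ be the Hilbert space where $Q_\partial$ is finite, with squared norm $Q_\partial$. By Proposition \ref{prop:int} below, the form $q_{\nu^j}$ is represented on $\mathcal D$ by a positive trace class operator $B_j$; formally $B_j=\Op^{-1}\T_{\nu^j}$. In particular $B_1$ has the same eigenvalues $e^{-E_0}\geqslant e^{-E_1}\geqslant\cdots$ as $\Op^{-1}$.

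The \emph{spectral determinant} and the \emph{fermionic traces} $Z(N)$ of \cite{GHM,CGM} are defined by
$$\Xi(\kappa)=\det(1+\kappa_1B_1+\dots+\kappa_gB_g)=\sum_{N\in\N^g}Z(N)\,\kappa^N .$$

\subsection{Harnack curves}

Let $P(X,Y)$ be a real Laurent polynomial with Newton polygon $\Pi$. Its \emph{amoeba} is the image of $\{P=0\}\subset(\C^*)^2$ under $(\log|X|,\log|Y|)$. Its \emph{Ronkin function} $R(\xi)$ is the mean of $\log|P|$ over the torus $|X|=e^{\xi_1}$, $|Y|=e^{\xi_2}$. We call $P$ \emph{Harnack} if its amoeba has the largest possible area, namely $\pi^2\Area(\Pi)$; see \cite{MR}.

\begin{proposition}[\cite{PR,MR,KOS}]\label{prop:harnack}
Let $P$ be Harnack.
\begin{enumerate}
\item The function $R$ is convex. The components of the complement of the amoeba are open convex sets $C_\nu$, labelled by distinct points $\nu\in L$, and $\nabla R=\nu$ on $C_\nu$. Every vertex of $\Pi$ occurs as a label.
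\item The function $R$ is of class $C^1$. On the interior of the amoeba minus a finite set, it is smooth and $\det\Hess R=\pi^{-2}$.
\end{enumerate}
\end{proposition}

We put $C_\nu=\emptyset$ for the labels that do not occur.

\subsection{The volume functional}

For $P$ Harnack and $v\in\Pi$, set
$$\tau(v)=\tau_P(v)=\inf_{\xi\in\R^2}\big(R(\xi)-v\cdot\xi\big).$$
Let $h(\xi)=\max_{v\in\Pi}v\cdot\xi$. Since $R-h$ is bounded, $\tau$ is finite, concave and continuous on $\Pi$, and the infimum is attained when $v$ is interior. The function $-\tau$ is the Legendre transform of $R$, known as the surface tension in \cite{KOS}. We call $\pi\tau$ the \emph{volume functional}.

\begin{example}
For $P=1+X+Y$ one has $\pi\tau(v)=\Lambda(\pi v_1)+\Lambda(\pi v_2)+\Lambda(\pi(1-v_1-v_2))$, where $\Lambda(x)=-\int_0^x\log|2\sin u|\,du$. This is the volume of an ideal hyperbolic tetrahedron. The three lattice points correspond to the angles $(\pi,0,0)$, up to order.
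\end{example}

For $1\leqslant j\leqslant g$ we write
$$t_j(P)=\tau_P(\nu^j),\qquad a_j(P)=\Area(C_{\nu^j}).$$
Up to normalisation, these are the $A$- and $B$-periods of $\log Y\,d\log X$ on the curve \cite{KO}.

Let $b\colon L_\partial\to\R$ be concave along each side of $\Pi$. We denote by $\mathcal H(b)$ the set of Harnack polynomials with $\tau_P=b$ on $L_\partial$, up to changing the signs of $P$, $X$ and $Y$. Prescribing $b$ amounts to prescribing the asymptotes of the tentacles of the amoeba and the scale of $P$. The following result is due to Kenyon and Okounkov \cite{KO} for plane curves of degree $d$, and was extended to all polygons by Olarte \cite{Ol}.

\begin{theorem}\label{thm:KO}
The map $a\colon\mathcal H(b)\to[0,\infty)^g$ is a homeomorphism. The curve $P_0=a^{-1}(0)$ is rational.
\end{theorem}

In the language of mirror symmetry, $\mathcal H(b)$ is the real part of the mirror family that contains the large radius limit, $b$ records the mass parameters, and $P_0$ is the \emph{maximal conifold point}.

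\subsection{The planar conjecture}

We let the coefficients depend on $\hbar$, and assume that
\begin{equation}\label{eq:hyp}
m_\nu=\lim_{\hbar\to\infty}k^{-1}\log c_\nu\in[-\infty,\infty)\ \text{ exists for all }\nu\in L_\partial,\text{ and is finite at the vertices.}
\end{equation}
Let $b$ be the least function on $L_\partial$ that is concave along each side and satisfies $b\geqslant m$. We can now state the conjecture precisely.

\begin{conj}[see \cite{GHM,MZ,KMZ,CGM}]\label{conj}
Under \eqref{eq:hyp}, the following hold as $\hbar\to\infty$.
\begin{enumerate}
\item For $\mu\in\R^g$, the quantity $k^{-2}\log\Xi(e^{k\mu_1},\dots,e^{k\mu_g})$ converges to a $C^1$ function $\F(\mu)$ such that
$$\F(t(P_0))=0,\qquad \nabla\F(t(P))=\frac{a(P)}{4\pi^2}\quad\text{for all }P\in\mathcal H(b).$$
\item If $P\in\mathcal H(b)$ has all $a_j(P)>0$, and $N/k\to a(P)/4\pi^2$, then
$$k^{-2}\log Z(N)\longrightarrow \F(t(P))-\frac{t(P)\cdot a(P)}{4\pi^2}.$$
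\item For each $j$, we have $k^{-1}\log\Tr B_j\to-t_j(P_0)$.
\end{enumerate}
\end{conj}

\begin{remark}
The relation in (1) between $A$- and $B$-periods is the B-model definition of the genus zero prepotential $4\pi^2\F$. The limit in (2) is its Legendre transform, the prepotential in the maximal conifold frame. The cited papers write these functions in bases of periods adapted to each example, and consider (1) at the points $\mu=t(P)$. Harnack curves allow a uniform statement.
\end{remark}

\subsection{Two analytic tools}

\begin{theorem}[H\"ormander {\cite[Chapter IV]{Ho}}]\label{thm:hor}
Let $W$ be a function on $\C$ such that $W-c|w|^2$ is subharmonic, with $c>0$. If $\int|\eta|^2e^{-W}<\infty$, there is a function $u$ with $\bar\partial u=\eta$ and $\int|u|^2e^{-W}\leqslant C\int|\eta|^2e^{-W}$, where $C$ depends only on $c$.
\end{theorem}

The second tool is an inequality of Gurvits \cite{Gu}. We recall its proof, since we need it for entire functions.

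\begin{lemma}\label{lem:cap}
All $Z(N)$ are non-negative. If all $N_j\geqslant1$, then
$$Z(N)\leqslant\inf_{\kappa\in(0,\infty)^g}\frac{\Xi(\kappa)}{\kappa^N}\leqslant Z(N)\prod_je\sqrt{N_j}.$$
\end{lemma}

\begin{proof}
When the $B_j$ have finite rank, $\Xi$ is a stable polynomial with non-negative coefficients \cite{BB}. In general it is a locally uniform limit of such polynomials. This gives the first two claims.

The class of these limits, with $0$ included, is closed under partial derivatives and under fixing a variable at a non-negative value. In one variable, an element $f=\sum f_n\kappa^n$ of the class is a limit of real-rooted polynomials. By Newton's inequalities, $(n!f_n)$ is log-concave with no internal zeros. If $f_N=0$, it follows that $\inf f/\kappa^N=0$. Otherwise there is $r>0$ with $n!f_nr^n\leqslant N!f_Nr^N$ for all $n$, whence
$$f(Nr)/(Nr)^N\leqslant N!\,e^NN^{-N}f_N\leqslant e\sqrt N f_N .$$
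Apply this to each variable in turn.
\end{proof}

\subsection{Notation and conventions}

\begin{itemize}
\item The letter $v$ denotes a point of $\Pi$, and $\nu$ a lattice point.
\item The letter $\xi$ denotes a point of the plane of the amoeba.
\item The letter $w$ denotes a point of the phase plane $\R^2$, identified with $\C$ by $w_1-iw_2$. Integrals in $w$ use Lebesgue measure.
\item Positive constants $c,C$ never depend on $k$, and may change from line to line.
\item We set
$$\varphi_v(w)=\frac{|w|^2}{4\pi}-v\cdot w+\frac{\pi|v|^2}{2}.$$
\end{itemize}

\section{Maximisers of the volume functional}\label{sec:geom}

\subsection{Flat and non-flat maximisers}

Fix a Harnack polynomial $P$, and define
$$\Psi(w)=\min_{v\in\Pi}\big(\varphi_v(w)-\tau(v)\big),\qquad D_\nu=C_\nu+\pi\nu,\qquad D=\bigcup_{\nu\in L}D_\nu .$$

\begin{theorem}\label{thm:geom}
The minimum defining $\Psi(w)$ is attained at a unique point $v(w)$, which depends continuously on $w$. Moreover:
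\begin{enumerate}
\item The set $\{w\mid v(w)=\nu\}$ contains $\overline{D_\nu}$ and has the same area as $C_\nu$. Every interior point of $\Pi$ is a value of $v(\cdot)$.
\item The function $\Psi$ has Lipschitz gradient, and $\Delta\Psi=\pi^{-1}\mathbf 1_D$ as distributions.
\item The function $\Psi(w)-|w|^2/4\pi+h(w)$ is bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\Psi(w)=|w|^2/4\pi-M(w)$, where $M(w)$ is the maximum on $\Pi$ of the strictly concave function $\tau(v)+v\cdot w-\pi|v|^2/2$. So the maximiser $v(w)$ is unique. Claim (3) holds because $\tau$ is bounded.

A point $v$ is the maximiser if and only if $\xi=w-\pi v$ is a subgradient of $-\tau$ at $v$. By Legendre duality this means
\begin{equation}\label{eq:crit}
v=\nabla R(\xi),\qquad w=\xi+\pi\nabla R(\xi).
\end{equation}
Since $\nabla R$ is monotone, $(w-w')\cdot(v(w)-v(w'))\geqslant\pi|v(w)-v(w')|^2$. Thus $\nabla M=v(\cdot)$ is Lipschitz, and $\xi\mapsto w$ is a homeomorphism of $\R^2$.

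By \eqref{eq:crit}, the set $\{v(w)=\nu\}$ is the translate by $\pi\nu$ of the closed convex set $\{\nabla R=\nu\}$. The latter contains $\overline{C_\nu}$. By Proposition \ref{prop:harnack}~(2), its intersection with the amoeba has measure zero. The range of $\nabla R$ contains the interior of $\Pi$. This proves (1).

As $\nabla\Psi$ is Lipschitz, it suffices to compute $\Delta\Psi=1/\pi-\Delta M$ almost everywhere. On $D$ we have $\Delta M=0$. The boundary of the amoeba is the union of the curves $\partial C_\nu$, on each of which $\xi\mapsto w$ is a translation, so its image has measure zero. Hence almost every $w\notin D$ comes from a point $\xi$ where $R$ is smooth and $\Hess R$ has eigenvalues $r_1,r_2$ with $r_1r_2=\pi^{-2}$. At such a point, \eqref{eq:crit} gives
$$\Delta M=\frac{r_1}{1+\pi r_1}+\frac{r_2}{1+\pi r_2}=\frac{r_1+r_2+2/\pi}{2+\pi(r_1+r_2)}=\frac1\pi .$$
This proves (2).
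\end{proof}

\subsection{The curve associated with a set of exponents}

\begin{definition}
A vector $\mu\in[-\infty,\infty)^L$ is \emph{adapted to $P$} if $\mu_\nu\leqslant\tau_P(\nu)$ for all $\nu\in L$, with equality whenever $C_\nu\neq\emptyset$.
\end{definition}

We first look at the boundary. Call $\nu\in L_\partial$ a \emph{corner} of $b$ if it is a vertex, or if $b_{\nu+e}+b_{\nu-e}<2b_\nu$, where $e$ is the primitive vector of its side.

Suppose that $P\in\mathcal H(b)$ and $C_\nu\neq\emptyset$, with $\nu\in L_\partial$. Then $\tau(v)\leqslant\tau(\nu)-(v-\nu)\cdot\xi$ for all $\xi$ in the open set $C_\nu$, so $\nu$ is a corner. The boundary conditions of adaptedness therefore hold for every $P\in\mathcal H(b)$ as soon as
\begin{equation}\label{eq:bdry}
\mu_\nu\leqslant b_\nu\ \text{ on }L_\partial,\quad\text{with equality at the corners.}
\end{equation}
The interior exponents, which we write $\mu_j=\mu_{\nu^j}$, can be arbitrary.

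\begin{lemma}\label{lem:exist}
Assume \eqref{eq:bdry}. For any $\mu_1,\dots,\mu_g\in[-\infty,\infty)$, the vector $\mu$ is adapted to some $P\in\mathcal H(b)$. Moreover $t$ is continuous on $\mathcal H(b)$, and $a_j(P)$ is bounded in terms of an upper bound for $t_j(P)$.
\end{lemma}

\begin{proof}
For $P\in\mathcal H(b)$ we have $R\geqslant h+\min b$. On $C_{\nu^j}$ this gives
$$c|\xi|\leqslant h(\xi)-\nu^j\cdot\xi\leqslant t_j(P)-\min b,$$
which bounds $a_j(P)$. The same inequality for $R$ shows that, locally in $P$, the infimum defining $t_j$ may be taken over a fixed compact set. Since the Mahler measure is continuous in the coefficients \cite{Bo}, the map $t$ is continuous.

By concavity $t_j\geqslant\min b$. So any exponent $\mu_j<\min b$ imposes the same condition as $\mu_j=-\infty$, namely $a_j=0$, and we may assume that all $\mu_j$ are finite.

By Theorem \ref{thm:KO} we can regard $t$ as a continuous function of $a$. Choose $A$ so large that $t_j\leqslant\mu_j$ implies $a_j<A$. Send $a\in[0,A]^g$ to the point of this cube nearest to $a+\mu-t(a)$. By Brouwer's theorem this map has a fixed point. At that point, for each $j$, one of the following holds:
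$$a_j=0\text{ and }t_j\geqslant\mu_j;\qquad 0<a_j<A\text{ and }t_j=\mu_j;\qquad a_j=A\text{ and }t_j\leqslant\mu_j .$$
The last case is excluded by the choice of $A$.
\end{proof}

\section{An integral formula for the spectral determinant}\label{sec:int}

For $\kappa\in[0,\infty)^g$, put $Q=Q_\partial+\sum_j\kappa_jq_{\nu^j}$. We define the \emph{occupation numbers} $n_j=\kappa_j\,\partial\log\Xi/\partial\kappa_j$.

\begin{proposition}\label{prop:int}
There is a unitary map $\psi\mapsto f$ from $L^2(\R)$ onto the space of entire functions in $L^2(\C,e^{-k\varphi_0})$ such that
\begin{equation}\label{eq:barg}
q_v=\int_\C|f|^2e^{-k\varphi_v}\qquad\text{for all }v\in\R^2 .
\end{equation}
The space $\mathcal D$ does not depend on the coefficients, and the $B_j$ are trace class. If $K(w)=\sup\{|f(w)|^2\mid Q(f)\leqslant1\}$, then
\begin{equation}\label{eq:trace}
\frac{\partial\log\Xi}{\partial\kappa_j}=\int_\C K\,e^{-k\varphi_{\nu^j}} .
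\end{equation}
\end{proposition}

The proof uses the following pointwise estimate.

\begin{lemma}\label{lem:mean}
If $f$ is entire and $w_0\in\C$, then
$$|f(w_0)|^2e^{-k\varphi_v(w_0)}\leqslant\frac{k}{4\pi^2}\int_\C|f|^2e^{-k\varphi_v}.$$
\end{lemma}

\begin{proof}
The function $\varphi_v(w)-|w-w_0|^2/4\pi$ is affine. Hence $|f|^2e^{-k\varphi_v}=|\tilde f|^2e^{-k|w-w_0|^2/4\pi}$ for some entire $\tilde f$. Apply the mean value inequality on circles around $w_0$, and use $\int e^{-k|w|^2/4\pi}=4\pi^2/k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:int}]
Let $G_{x,p}(y)=(\pi\hbar)^{-1/4}e^{ipy/\hbar-(y-x)^2/2\hbar}$. The Bargmann transform identifies $L^2(\R)$ with the stated space of entire functions, in such a way that
$$|f(w)|^2e^{-k\varphi_0(w)}\,dw=|\langle\psi,G_{x,p}\rangle|^2\,\frac{dx\,dp}{2\pi\hbar},\qquad (x,p)=kw .$$
For $v=(r,0)$, Plancherel's formula in $p$ and a Gaussian integral in $x$ give
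$$\int|\langle\psi,G_{x,p}\rangle|^2e^{rx}\,\frac{dx\,dp}{2\pi\hbar}=e^{\hbar r^2/4}\int|\psi(y)|^2e^{ry}\,dy .$$
This is \eqref{eq:barg} for such $v$. The harmonic oscillator rotates both $w$ and $(\mathsf x,\mathsf p)$, so \eqref{eq:barg} holds for every $v$.

For fixed $k$ and $v\in\Pi$, the weight $e^{-k\varphi_v}$ is bounded by a constant times the sum of the weights of the vertices. Hence $\mathcal D$ is independent of the coefficients, and $Q$ is an equivalent squared norm on it.

For any $Q$-orthonormal basis $(f_n)$ we have $K=\sum|f_n|^2$. So the right side of \eqref{eq:trace} equals $\sum_nq_{\nu^j}(f_n)$. Apply Lemma \ref{lem:mean} at the vertices of $\Pi$. For fixed $k$, it bounds $Ke^{-k\varphi_{\nu^j}}$ by a multiple of $e^{-k(h(w)-\nu^j\cdot w)}$, which is integrable. Taking $\kappa=0$ shows that $B_j$ is trace class. In general, with $B=\sum\kappa_iB_i$, the sum is $\Tr\big((1+B)^{-1}B_j\big)$, which is the left side of \eqref{eq:trace}.
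\end{proof}

\begin{remark}
Polynomials are dense in $\mathcal D$. Indeed, as $r\to1^-$ we have $\varphi_v(w/r)\geqslant\varphi_v(w)-C(1-r)$, which implies $f(r\,\cdot)\to f$ in $\mathcal D$. The Taylor series of $f(r\,\cdot)$ converges for the radial weight $e^{-kr^2\varphi_0}$, hence in $\mathcal D$. Thus $\Op$ is the Friedrichs extension of $\sum c_\nu\T_\nu$ from the span of the Hermite functions.
\end{remark}

\section{Proving the planar conjecture}\label{sec:proof}

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds for every $\Pi$ and all coefficients satisfying \eqref{eq:hyp}.
\end{theorem}

The proof is divided as follows.
\begin{itemize}
\item In Sections \ref{sub:upper} and \ref{sub:lower} we compare $K$ with $e^{k\Psi}$, from above and from below.
\item In Section \ref{sub:occ} we deduce the asymptotics of the occupation numbers and of the traces.
\item In Section \ref{sub:det} we integrate them to obtain the determinant.
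\item In Section \ref{sub:end} we pass to general coefficients and to the fermionic traces.
\end{itemize}

In Sections \ref{sub:upper} to \ref{sub:occ}, we fix a Harnack polynomial $P$ and a vector $\mu$ adapted to it. We take $k\geqslant1$, $c_\nu=e^{k\mu_\nu}$ and $\kappa_j=e^{k\mu_j}$, so that
$$Q(f)=\int_\C|f|^2\sum_{\nu\in L}e^{-k(\varphi_\nu-\mu_\nu)} .$$
We use the same formula for functions that are not holomorphic. Set $\varphi=\min_{\nu\in L}(\varphi_\nu-\mu_\nu)$. Adaptedness and Theorem \ref{thm:geom} give
\begin{equation}\label{eq:obst}
\Psi\leqslant\varphi\leqslant\Psi+C\ \text{ on }\C,\qquad\Psi=\varphi\ \text{ on }\overline D .
\end{equation}
For the second inequality we used that $\mu$ is finite at the vertices.

\subsection{An upper bound on the whole plane}\label{sub:upper}

\begin{lemma}\label{lem:upper}
We have $K\leqslant\dfrac{k}{4\pi^2}\,e^{k\Psi}$ on $\C$.
\end{lemma}

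\begin{proof}
Let $Q(f)\leqslant1$. Lemma \ref{lem:mean}, applied to each $\nu$, gives $|f|^2\leqslant(k/4\pi^2)e^{k\varphi}$. By \eqref{eq:obst}, the function
$$U=\log|f|^2-k\Psi-\log(k/4\pi^2)$$
is bounded above on $\C$ and non-positive on $\overline D$. By Theorem \ref{thm:geom}~(2), it is subharmonic outside $\overline D$.

Choose a closed disc in $D$, with centre $w_*$ and radius $r$. For $\varepsilon>0$, apply the maximum principle outside $\overline D$ to $U-\varepsilon\log(|w-w_*|/r)$, which tends to $-\infty$ at infinity. Letting $\varepsilon\to0$ gives $U\leqslant0$.
\end{proof}

\subsection{Lower bounds}\label{sub:lower}

\begin{lemma}\label{lem:lower}
Fix $w_0\in\C$.
\begin{enumerate}
\item If $w_0\in D$, then $K(w_0)\geqslant(1-o(1))\dfrac{k}{4\pi^2}\,e^{k\Psi(w_0)}$ as $k\to\infty$.
\item If $w_0\notin\overline D$, then $K(w_0)\geqslant c\,e^{k\Psi(w_0)}$.
\end{enumerate}
\end{lemma}

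\begin{proof}
Take a small disc $\Omega$ centred at $w_0$, and a smooth function $0\leqslant\chi\leqslant1$ supported in $\Omega$ and equal to $1$ near $w_0$. Let $s$ be holomorphic on $\Omega$. Consider the weight
$$W=(k-1)\Psi+\frac{|w|^2}{8\pi}+\log|w-w_0|^2 .$$
Since $\Psi$ is subharmonic, Theorem \ref{thm:hor} applies with a constant independent of $k$. It gives a solution $u$ of $\bar\partial u=s\,\bar\partial\chi$.

By \eqref{eq:obst} and Theorem \ref{thm:geom}~(3), we have $W\leqslant k\varphi+C$ on $\C$. On the support of $\bar\partial\chi$ we have $W\geqslant k\Psi-C$. Therefore
\begin{equation}\label{eq:corr}
Q(u)\leqslant C\int_\C|u|^2e^{-W}\leqslant C\int_{\operatorname{supp}\bar\partial\chi}|s|^2e^{-k\Psi}.
\end{equation}
Near $w_0$ the function $u$ is holomorphic and $e^{-W}$ is not integrable, so $u(w_0)=0$. Thus $f=\chi s-u$ is entire, and $f(w_0)=s(w_0)$.

(1) Take $\overline\Omega\subset D_\nu$. There $\Psi=\varphi_\nu-\mu_\nu$, so we can choose $s$ with $|s|^2=e^{k\Psi-k|w-w_0|^2/4\pi}$. By \eqref{eq:corr}, $Q(u)$ is exponentially small. Since the minimiser in Theorem \ref{thm:geom} is unique, $\varphi_{\nu'}-\mu_{\nu'}>\Psi$ on $\overline\Omega$ for all $\nu'\neq\nu$. Hence $Q(\chi s)\leqslant(1+o(1))4\pi^2/k$, and the same bound holds for $Q(f)$.

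(2) Take $\Omega$ disjoint from $\overline D$. There $\Psi$ is harmonic, so we can choose $s$ with $|s|^2=e^{k\Psi}$. Then $Q(u)$ and $Q(\chi s)$ are bounded, by \eqref{eq:corr} and \eqref{eq:obst}.

In both cases we conclude with $K(w_0)\geqslant|s(w_0)|^2/Q(f)$.
\end{proof}

\subsection{Occupation numbers and traces}\label{sub:occ}

For each $j$, put
$$\delta_j=\varphi_{\nu^j}-t_j(P)-\Psi .$$
By Theorem \ref{thm:geom}, we have $\delta_j\geqslant0$ and $\delta_j\geqslant c|w|-C$. The zero set of $\delta_j$ is non-empty and has area $a_j(P)$.

\begin{proposition}\label{prop:occ}
We have $n_j/k\to a_j(P)/4\pi^2$ as $k\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{eq:trace} and Lemma \ref{lem:upper},
$$\frac{n_j}{k}\leqslant\frac{1}{4\pi^2}\int_\C e^{-k\delta_j}.$$
The right side tends to $a_j(P)/4\pi^2$, by dominated convergence. This suffices if $a_j(P)=0$. Otherwise $\varphi_{\nu^j}-\mu_j=\Psi$ on $D_{\nu^j}$. Lemma \ref{lem:lower}~(1) and Fatou's lemma on this set then give the matching lower bound.
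\end{proof}

\begin{proposition}\label{prop:trace}
Suppose that $P=P_0$ and that all interior exponents are $-\infty$. Then
$$c\,k^{-1}e^{-kt_j(P_0)}\leqslant\|B_j\|\leqslant\Tr B_j\leqslant C\,k\,e^{-kt_j(P_0)} .$$
\end{proposition}

\begin{proof}
Here $Q=Q_\partial$. The last inequality follows from \eqref{eq:trace} at $\kappa=0$, Lemma \ref{lem:upper} and the bound $\int e^{-k\delta_j}\leqslant\int e^{-\delta_j}<\infty$.

For the first one, choose $w_0$ with $v(w_0)=\nu^j$. As $D_{\nu^j}$ is empty and $v(\cdot)=\nu$ on $\overline{D_\nu}$, we have $w_0\notin\overline D$. Lemmas \ref{lem:mean} and \ref{lem:lower}~(2) give
$$\|B_j\|=\sup_f\frac{q_{\nu^j}(f)}{Q(f)}\geqslant\frac{4\pi^2}{k}K(w_0)e^{-k\varphi_{\nu^j}(w_0)}\geqslant\frac ck\,e^{-kt_j(P_0)} .\qedhere$$
\end{proof}

\subsection{From occupation numbers to the determinant}\label{sub:det}

We keep boundary coefficients $e^{k\mu_\nu}$ satisfying \eqref{eq:bdry}. From now on, $\mu$ denotes the vector of interior exponents only.

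By Lemma \ref{lem:exist}, each $\mu$ is adapted to some $P\in\mathcal H(b)$. By Proposition \ref{prop:occ}, the vector $a(P)$ is determined by $\mu$. Since $a$ is injective, so is $P$. We denote this vector by $A(\mu)$. It depends on the boundary exponents only through $b$, and it satisfies
$$A(t(P))=a(P)\quad\text{for all }P\in\mathcal H(b).$$
The map $A$ is continuous on $\R^g$. Indeed, it is locally bounded by Lemma \ref{lem:exist}, and its graph is closed because $t$ is continuous.

\begin{proposition}\label{prop:det}
The functions $\F_k(\mu)=k^{-2}\log\Xi(e^{k\mu_1},\dots,e^{k\mu_g})$ converge locally uniformly on $\R^g$ to a convex $C^1$ function $\F$, with $\nabla\F=A/4\pi^2$ and $\F(t(P_0))=0$.
\end{proposition}

\begin{proof}
The function $\F_k$ is convex because $Z(N)\geqslant0$, and $\partial_j\F_k=n_j/k$.

Fix $\mu$, write $\mathbf 1=(1,\dots,1)$, and choose $s_0<0$ with $\mu_j+s_0<t_j(P_0)$ for all $j$. Since $\log\Xi\leqslant\sum\kappa_j\Tr B_j$, Proposition \ref{prop:trace} shows that $\F_k(\mu+s_0\mathbf 1)\to0$.

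The derivative of $s\mapsto\F_k(\mu+s\mathbf 1)$ is non-negative and increasing, and it converges pointwise by Proposition \ref{prop:occ}. It is therefore uniformly bounded on $[s_0,0]$, and
$$\F_k(\mu)\longrightarrow\F(\mu):=\frac1{4\pi^2}\int_{s_0}^0\sum_jA_j(\mu+s\mathbf 1)\,ds .$$
If $\mu_j\leqslant t_j(P_0)$ for all $j$, then $\mu$ is adapted to $P_0$ and $A(\mu)=0$. Hence $\F(t(P_0))=0$.

Pointwise convergence of convex functions is locally uniform. The limit $A(\mu)/4\pi^2$ of the gradients is a subgradient of $\F$ at $\mu$. As $A$ is continuous, $\F$ is $C^1$ with this gradient.
\end{proof}

\subsection{Conclusion and comments}\label{sub:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Q^+$ be the boundary form with coefficients $e^{kb_\nu}$. Let $Q^-$ be the form with the same coefficients at the corners of $b$, and with coefficient $0$ elsewhere. Both satisfy \eqref{eq:bdry}.

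We have $m_\nu\leqslant b_\nu$, with equality at the corners. So, for every $\varepsilon>0$ and all large $k$,
\begin{equation}\label{eq:sand}
e^{-\varepsilon k}Q^-\leqslant Q_\partial\leqslant e^{\varepsilon k}Q^+ .
\end{equation}
By the min-max principle, $\Xi(\kappa)$ and $\Tr B_j$ decrease when $Q_\partial$ increases. Multiplying $Q_\partial$ by a constant divides every $B_j$ by that constant. Thus (1) follows from Proposition \ref{prop:det} and the continuity of $\F$, and (3) follows from Proposition \ref{prop:trace}.

For (2), put $\lambda=a(P)/4\pi^2$. By Lemma \ref{lem:cap},
$$k^{-2}\log Z(N)=\inf_\mu\big(\F_k(\mu)-\mu\cdot N/k\big)+O(k^{-2}\log k),$$
where $\F_k$ now refers to the given coefficients. By Theorem \ref{thm:KO}, the range of $\nabla\F$ contains a neighbourhood of $\lambda$. Hence the convex function $\F(\mu)-\lambda\cdot\mu$ tends to $+\infty$ at infinity. Its gradient vanishes at $t(P)$, which is therefore a minimiser. The convex functions under the infimum converge to it locally uniformly, so their infima converge to $\F(t(P))-\lambda\cdot t(P)$.
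\end{proof}

We also obtain the distribution of the eigenvalues of $\Op$.

\begin{corollary}
Assume \eqref{eq:hyp}. Let $P\in\mathcal H(b)$ satisfy $a_j(P)=0$ for all $j\geqslant2$. Then
$$\lim_{\hbar\to\infty}\ \frac1k\,\#\{n\mid E_n\leqslant k\,t_1(P)\}=\frac{a_1(P)}{4\pi^2}.$$
\end{corollary}

\begin{proof}
By \eqref{eq:sand} and min-max, it is enough to treat $Q^\pm$ and to show that the rescaled counting function converges to a continuous limit. Take $\kappa_1=e^{kx}$ and $\kappa_j=0$ for $j\geqslant2$. Then $n_1(x)=\sum_n(1+e^{E_n-kx})^{-1}$. Writing $\mathcal N(x)=\#\{n\mid E_n\leqslant kx\}$, we get
$$\frac{\mathcal N(x-\varepsilon)}{1+e^{-k\varepsilon}}\leqslant n_1(x)\leqslant\mathcal N(x+\varepsilon)+2e^{-k\varepsilon}n_1(x+\varepsilon).$$
As in Lemma \ref{lem:exist}, an exponent $-\infty$ imposes the same condition as an exponent below $\min b$. So, by Proposition \ref{prop:occ}, $n_1(x)/k$ converges to a continuous function of $x$. Its value at $x=t_1(P)$ is $a_1(P)/4\pi^2$.
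\end{proof}

We end this section with two comments.
\begin{itemize}
\item The corollary has the form of a Bohr--Sommerfeld rule, although $\hbar$ is large. The area is that of a hole of the amoeba, and the energy is $k$ times the dual period.
\item The genus one term of the conjecture would require sharp estimates for $K$ near $\partial D$, which Lemmas \ref{lem:upper} and \ref{lem:lower} do not provide.
\end{itemize}

\section{The case of fixed coefficients}\label{sec:vol}

We now suppose that the $c_\nu$ do not depend on $\hbar$, so that $b=0$. Let $\tau=\tau_{P_0}$. Recall that $V_1,\dots,V_m$ are the vertices of $\Pi$ in counterclockwise order, and that $e_i=V_i-V_{i-1}$.

An \emph{angle structure over $v$} is a vector $\alpha\in(0,\pi)^m$ with $\sum\alpha_i=\pi$ and $\sum\alpha_iV_i=\pi v$. Its \emph{volume} is
$$\Vol(\alpha)=\sum_{i<j}\det(e_i,e_j)\,\Lambda(\alpha_{ij}),\qquad\alpha_{ij}=\alpha_i+\dots+\alpha_{j-1}.$$
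Since $2\Lambda(\theta)$ is the volume of the ideal tetrahedron with vertices $0,\infty,1,e^{2i\theta}$, this is a weighted sum of signed hyperbolic volumes.

\begin{theorem}\label{thm:vol}
For every $v$ interior to $\Pi$, the maximum of $\Vol$ over the angle structures over $v$ is attained, and equals $\pi\tau(v)$. Let $\mathcal V$ be this maximum for $v=0$. Then both $E_0$ and $-\log\Tr\Op^{-1}$ are equal to
$$\frac{\hbar}{2\pi^2}\,\mathcal V+O(\log\hbar)\qquad\text{as }\hbar\to\infty .$$
\end{theorem}

Dilogarithm formulas for rational Harnack curves go back to \cite{Ke,KO}; see also \cite{DKS}. We give a direct proof of the version above.

Let $s_1,\dots,s_m$ be distinct points in counterclockwise order on the unit circle. For $s$ in the open unit disc, let $\alpha_i(s)$ be $\pi$ times the harmonic measure of the arc $(s_i,s_{i+1})$ seen from $s$. Let $J$ be the rotation by $\pi/2$, and set
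$$\bar v(s)=\frac1\pi\sum_i\alpha_i(s)V_i,\qquad \bar\xi(s)=\sum_i\log|s-s_i|\,Je_i,\qquad G(s)=\Vol(\alpha(s)).$$
Every angle structure is $\alpha(0)$ for some choice of the $s_i$. There are bounded harmonic functions $\beta_j(s)=\arg(s_j-s)+\mathrm{const}$ such that $\alpha_{ij}=\beta_j-\beta_i$. In these terms, $d\bar v=-\pi^{-1}\sum_je_j\,d\beta_j$.

We use the parametrisation of rational Harnack curves \cite{KO,Ol}, together with the expression of $\nabla R$ by the arguments of $X$ and $Y$ \cite{KOS}. For $P_0\in\mathcal H(0)$ they give the following statement.
\begin{itemize}
\item[$(*)$] There are points $s_i$ and a vector $\xi_0\in\R^2$ such that $\xi_0+\bar\xi$ maps the disc homeomorphically onto the interior of the amoeba, and $\nabla R(\xi_0+\bar\xi(s))=\bar v(s)$. The map $\bar v$ is a bijection onto the interior of $\Pi$.
\end{itemize}

\begin{lemma}\label{lem:G}
For any choice of the $s_i$, there are constants $\gamma_j$ such that
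$$dG=\sum_j(\bar\xi\cdot e_j-\gamma_j)\,d\beta_j .$$
Moreover $\Delta G=-2\pi^2\det D\bar v$.
\end{lemma}

\begin{proof}
Since $\Lambda'=-\log|2\sin|$, we have
$$dG=-\sum_{i\neq j}\det(e_i,e_j)\log|2\sin(\beta_j-\beta_i)|\,d\beta_j .$$
A M\"obius transformation sending $s$ to $0$ shows that
$$|2\sin(\beta_j-\beta_i)|=\frac{|s_i-s_j|\,(1-|s|^2)}{|s-s_i|\,|s-s_j|}.$$
The factors that do not depend on $i$ contribute nothing, because $\sum_ie_i=0$. As $Je_i\cdot e_j=\det(e_i,e_j)$, the first formula follows.

The Cauchy--Riemann equations give $\nabla\log|s-s_i|\cdot\nabla\beta_j=-\det(\nabla\beta_i,\nabla\beta_j)$. Hence
$$\Delta G=-2\sum_{i<j}\det(e_i,e_j)\det(\nabla\beta_i,\nabla\beta_j).$$
This is $-2\pi^2\det D\bar v$, by the Cauchy--Binet formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
For any choice of the $s_i$, consider the bounded continuous function $H=\pi\tau\circ\bar v-G$ on the disc. When $s$ tends to a point of the open arc $(s_i,s_{i+1})$, we have $\bar v\to V_i$ and $G\to0$. Since $\tau(V_i)=0$, it follows that $H\to0$.

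By Proposition \ref{prop:harnack} and Legendre duality, $\tau$ is smooth with $\det\Hess\tau=\pi^2$ on the interior of $\Pi$ minus a finite set. The function $\sqrt{\det}$ is concave and monotone on positive matrices. So the mollifications $\tau_\varepsilon$ of $\tau$ are concave and satisfy $\det\Hess\tau_\varepsilon\geqslant\pi^2$. As $\bar v$ is harmonic, the inequality of arithmetic and geometric means gives
$$\Delta(\tau_\varepsilon\circ\bar v)=\Tr\big(D\bar v^{\top}\,\Hess\tau_\varepsilon\,D\bar v\big)\leqslant-2\pi\,|\det D\bar v| .$$
Letting $\varepsilon\to0$ and using Lemma \ref{lem:G}, we find that $H$ is superharmonic. It is bounded, and its boundary values vanish outside a finite set, so $H\geqslant0$. At $s=0$ this says that $\Vol(\alpha)\leqslant\pi\tau(v)$ for every angle structure $\alpha$ over $v$.

Now choose the $s_i$ as in $(*)$. From $\tau(\nabla R(\xi))=R(\xi)-\xi\cdot\nabla R(\xi)$ we get
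$$d(\pi\tau\circ\bar v)=-\pi(\xi_0+\bar\xi)\cdot d\bar v=\sum_j\big((\xi_0+\bar\xi)\cdot e_j\big)\,d\beta_j .$$
By Lemma \ref{lem:G}, $dH$ is a linear combination of the $d\beta_j$ with constant coefficients. Thus $H$ is harmonic, and therefore zero. As $\bar v$ is onto, the bound $\pi\tau(v)$ is attained for every interior $v$.

Finally, \eqref{eq:sand} holds with constants in place of $e^{\pm\varepsilon k}$. Proposition \ref{prop:trace} for $j=1$ then gives the asymptotics, since $k\,t_1(P_0)=\hbar\mathcal V/2\pi^2$.
\end{proof}

\begin{example}
For a triangle there is a single angle structure over $0$, given by the barycentric coordinates of $0$. Then $\mathcal V$ is $2\Area(\Pi)$ times the volume of the ideal tetrahedron with these angles. This recovers the rates obtained from the explicit kernel in \cite{KM,MZ}.

When a lattice automorphism of $\Pi$ permutes the vertices cyclically, the uniqueness of $P_0$ shows that the maximiser given by $(*)$ has equal angles. Write $v_3=3\Lambda(\pi/3)$ and $v_8=8\Lambda(\pi/4)$ for the volumes of the regular ideal tetrahedron and octahedron. We obtain the following values.
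$$\begin{array}{l|l|l}
\text{Threefold}&\text{Vertices of }\Pi&\mathcal V\\ \hline
\text{local }\mathbb P^2&(1,0),\ (0,1),\ (-1,-1)&3v_3\\
\text{local }\mathbb P^1\times\mathbb P^1&\pm(1,0),\ \pm(0,1)&v_8\\
\text{local }\mathbb P^2\text{ blown up at three points}&\pm(1,0),\ \pm(1,1),\ \pm(0,1)&5v_3
\end{array}$$
The first two lines agree with \cite{MZ,KMZ}.
\end{example}

\begin{thebibliography}{ADKMV}

\bibitem[ADKMV]{ADKMV} M. Aganagic, R. Dijkgraaf, A. Klemm, M. Mari\~no and C. Vafa, \emph{Topological strings and integrable hierarchies}, Comm. Math. Phys. 261 (2006).

\bibitem[AHM]{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, \emph{Berezin transform in polynomial Bergman spaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem[AK]{AK} J. E. Andersen and R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014).

\bibitem[ADPZ]{ADPZ} K. Astala, E. Duse, I. Prause and X. Zhong, \emph{Dimer models and conformal structures}, arXiv:2004.02599.

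\bibitem[BGP]{BGP} F. Ben Aribi, F. Gu\'eritaud and E. Piguet-Nakazawa, \emph{Geometric triangulations and the Teichm\"uller TQFT volume conjecture for twist knots}, Quantum Topol. 14 (2023); arXiv:1903.09480.

\bibitem[BW]{BW} F. Ben Aribi and K. H. Wong, \emph{The Andersen--Kashaev volume conjecture for FAMED geometric triangulations}, arXiv:2410.10776.

\bibitem[Be]{Be} R. Berman, \emph{Bergman kernels for weighted polynomials and weighted equilibrium measures of $\C^n$}, Indiana Univ. Math. J. 58 (2009).

\bibitem[BB]{BB} J. Borcea and P. Br\"and\'en, \emph{Applications of stable polynomials to mixed determinants: Johnson's conjectures, unimodality, and symmetrized Fischer products}, Duke Math. J. 143 (2008).

\bibitem[Bo]{Bo} D. W. Boyd, \emph{Uniform approximation to Mahler's measure in several variables}, Canad. Math. Bull. 41 (1998).

\bibitem[CGM]{CGM} S. Codesido, A. Grassi and M. Mari\~no, \emph{Spectral theory and mirror curves of higher genus}, Ann. Henri Poincar\'e 18 (2017).

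\bibitem[DKS]{DKS} C. Doran, M. Kerr and S. Sinha Babu, \emph{$K_2$ and quantum curves}, Adv. Theor. Math. Phys. 27 (2023).

\bibitem[FG]{FG} D. Futer and F. Gu\'eritaud, \emph{From angled triangulations to hyperbolic structures}, Contemp. Math. 541 (2011).

\bibitem[GHM]{GHM} A. Grassi, Y. Hatsuda and M. Mari\~no, \emph{Topological strings from quantum mechanics}, Ann. Henri Poincar\'e 17 (2016).

\bibitem[Gu]{Gu} L. Gurvits, \emph{On multivariate Newton-like inequalities}, in Advances in Combinatorial Mathematics, Springer, 2009.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem[KM]{KM} R. Kashaev and M. Mari\~no, \emph{Operators from mirror curves and the quantum dilogarithm}, Comm. Math. Phys. 346 (2016).

\bibitem[KMZ]{KMZ} R. Kashaev, M. Mari\~no and S. Zakany, \emph{Matrix models from operators and topological strings, 2}, Ann. Henri Poincar\'e 17 (2016).

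\bibitem[Ke]{Ke} R. Kenyon, \emph{The Laplacian and Dirac operators on critical planar graphs}, Invent. Math. 150 (2002).

\bibitem[KO]{KO} R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).

\bibitem[KOS]{KOS} R. Kenyon, A. Okounkov and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).

\bibitem[LST]{LST} A. Laptev, L. Schimmer and L. Takhtajan, \emph{Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves}, Geom. Funct. Anal. 26 (2016).

\bibitem[MZ]{MZ} M. Mari\~no and S. Zakany, \emph{Matrix models from operators and topological strings}, Ann. Henri Poincar\'e 17 (2016).

\bibitem[MR]{MR} G. Mikhalkin and H. Rullg\aa rd, \emph{Amoebas of maximal area}, Int. Math. Res. Not. (2001).

\bibitem[Ol]{Ol} J. A. Olarte, \emph{The moduli space of Harnack curves in toric surfaces}, Forum Math. Sigma 9 (2021).

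\bibitem[PR]{PR} M. Passare and H. Rullg\aa rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004).

\bibitem[Za]{Za} S. Zakany, \emph{Matrix models for topological strings: exact results in the planar limit}, arXiv:1810.08608.

\end{thebibliography}

\end{document}
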